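\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\begin{document}

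\title{A K3 mirror for Gushel--Mukai fourfolds from infinitesimal gradings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove homological mirror symmetry for the zero summand of the monotone Fukaya category of a Gushel--Mukai fourfold, the only summand whose quantum cohomology has dimension greater than one. It is equivalent to the two-periodic derived category of the K3 surface with transcendental lattice $\diag(2,2)$. The proof combines infinitesimal gradings with a loop of embedded Milnor fibers, which forces a Fukaya $A_\infty$-algebra to be non-formal. As applications, we determine the action of the symplectomorphism group on cohomology, and show that the symplectic Torelli group surjects onto a free group of infinite rank.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth Gushel--Mukai fourfold with a monotone K\"ahler form $\omega$. Its small quantum cohomology is the product of four copies of $\C$ and a local algebra $QH^*(X)_0$ of dimension $24$ \cite{BMP,Kim}. Kim \cite{Kim} showed that the last factor has a natural grading under which it resembles the cohomology of a K3 surface. He also showed that the corresponding Fukaya summand $\cF(X)_0$, although only $\Z/2$-graded, has infinitesimal Calabi--Yau dimension $2$.

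Mirror symmetry suggests a reason for this: $\cF(X)_0$ should be the derived category of an actual K3 surface, with its grading reduced modulo $2$. We prove that this is so, and we identify the surface.

Throughout, we work over $\C$ and set the Novikov variable to $1$. Let
\[
G=\{\diag(t_0,t_1,t_2,t_3)\mid t_i^4=1,\ t_0t_1t_2t_3=1\}/\text{scalars}\cong(\Z/4)^2,
\]
and let $Y$ be the minimal resolution of the quotient of the Fermat quartic surface by $G$. This is a K3 surface. We write $N(Y)$ for its algebraic Mukai lattice and $D^b(Y)_{\Z/2}$ for its split-closed two-periodic derived category. The \emph{vanishing lattice} $\Lambda\subset H^4(X;\Z)$ is the orthogonal complement of the classes coming from $\Gr(2,5)$. By \cite{DIM},
\begin{equation}\label{eqn:lattice}
\Lambda\cong E_8^{\oplus2}\oplus U^{\oplus 2}\oplus A_1^{\oplus2},
\end{equation}
of signature $(20,2)$.

\begin{thm}[Theorems \ref{thm:mirror}, \ref{thm:lattice}]\label{thm:intro-mirror}
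There is a quasi-equivalence of $\Z/2$-graded $A_\infty$-categories
\[
D^\pi\cF(X)_0\simeq D^b(Y)_{\Z/2}.
\]
The category $\cF(X)_0$ is split-generated by $27$ Lagrangian spheres, and its open--closed and closed--open maps are isomorphisms. Every Lagrangian sphere in $X$ corresponds to a spherical object of $D^b(Y)$, and taking Mukai vectors gives an isometry $\Lambda(-1)\cong N(Y)$.
\end{thm}

The surface $Y$ has Picard rank $20$ and transcendental lattice $\diag(2,2)$, so it is one of Vinberg's two ``most algebraic'' K3 surfaces \cite{Vinberg}.

The equivalence makes the theory of derived autoequivalences available for the study of symplectic mapping classes. Let $O^\#(\Lambda)$ be the group of isometries of $\Lambda$ that act trivially on the discriminant group and preserve the orientation of negative definite planes. The \emph{symplectic Torelli group} $\mathcal I(X)$ is the kernel of the action of $\pi_0\Symp(X,\omega)$ on $H^*(X;\Z)$.

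\begin{thm}[Theorems \ref{thm:image}, \ref{thm:torelli}]\label{thm:intro-torelli}
There is an exact sequence
\[
1\to\mathcal I(X)\to\pi_0\Symp(X,\omega)\to O^\#(\Lambda)\to1 .
\]
The group $\mathcal I(X)$ surjects onto a free group of infinite rank, and so does the kernel of $\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)$. In particular, neither group is finitely generated.
\end{thm}

Earlier mirror theorems for non-semisimple Fukaya summands of Fano manifolds include those of Smith for intersections of two quadrics \cite{Smith} and Sheridan for projective hypersurfaces \cite{Sheridan}. For Gushel--Mukai fourfolds, \cite{Kim} computes the infinitesimal dimension and embeds the braid group $B_4$ in $\pi_0\Symp(X,\omega)$, but does not determine the category. Infinitely generated symplectic Torelli groups of K3 surfaces were found by Sheridan--Smith \cite{SheridanSmith} and Smirnov \cite{Smirnov}. Like the former, we deduce our statement from mirror symmetry and the theorem of Bayer--Bridgeland \cite{BB}.

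\subsection{A quartic family of $A_\infty$-structures}

We follow the strategy that Seidel introduced for the quartic surface \cite{SeidelQuartic}: compute the Floer cohomology algebra of a collection of spheres, and then locate the Fukaya category in the moduli space of $A_\infty$-structures on that algebra. Our starting observation is that $X$ contains the Milnor fiber $M$ of
\begin{equation}\label{eqn:W}
W=x_1^4+x_2^4+x_3^4+x_4^2+x_5^2.
\end{equation}
The $27$ vanishing cycles of $W$ have a Floer cohomology algebra $A$ which is a trivial extension.

Kim's straightening theorem gives this algebra an integer grading, compatible with all higher products, in which the four-dimensional spheres have dimension $2$. Lekili--Ueda \cite{LU} classified the $A_\infty$-structures on $A$ with that grading. They correspond to the $G$-quotients of the quartics
\begin{equation}\label{eqn:quartic}
S_u=\{x_1^4+x_2^4+x_3^4+u_1x_0x_1x_2x_3+u_4x_0^4=0\}\subset\mathbb P^3,\qquad u=(u_1,u_4)\in\C^2.
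\end{equation}
Since $X$ has Fano index $2$, the coefficient $u_1$ vanishes.

\subsection{A relation among vanishing cycles}

The main difficulty is to show that $u_4\neq0$, that is, that the $A_\infty$-structure is not formal. The coefficient $u_4$ first appears in the operation $\mu^{10}$, and we do not compute it by counting polygons.

Instead, we use automorphisms of $\Gr(2,5)$ to construct a loop of Milnor fibers inside the fixed manifold $X$, whose monodromy acts nontrivially on $H_4(M)$. This produces two vanishing cycles which are Hamiltonian isotopic in $X$ but have different classes in $M$. A formal $A_\infty$-structure would remember these classes, so the structure is not formal. Consequently $S_u$ is the Fermat quartic. Its smoothness then implies split-generation, by a theorem of Ganatra \cite{Ganatra}.

The results that we take from \cite{Kim} are collected in Theorem \ref{thm:Kim}. We make no claim about the four Fukaya summands with nonzero eigenvalue.

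\subsection{Organization of the paper}

Sections 2 and 3 are algebraic. Section 2 compares $\Z$-graded and $\Z/2$-graded modules and recalls the classification of $A_\infty$-structures on $A$. Section 3 constructs a homomorphism from the cohomologically trivial autoequivalences of a K3 surface to a free group. In Section 4 we construct the loop of Milnor fibers and compute Floer cohomology. Section 5 proves the two main theorems.

\section{Algebra of periodic categories}

In this section we show that rigid objects and autoequivalences of a two-periodic category can be given integer gradings. We then give a criterion for an $A_\infty$-algebra to be Morita equivalent to $Y$.

\subsection{Folding and rigid modules}

The \emph{folding} of a $\Z$-graded $A_\infty$-algebra or module is obtained by reducing degrees modulo $2$, and is denoted by a subscript $\Z/2$. Equivalently, one extends scalars to Laurent polynomials in a variable of degree $2$. Folding preserves Morita equivalences and homological smoothness, and it commutes with taking $\Ext^*$ between perfect modules. If $\cA$ is the endomorphism algebra of a split-generator of $D^b(Y)$, we set $D^b(Y)_{\Z/2}=\Perf\cA_{\Z/2}$.

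The next lemma is a variant of the equivariance of rigid modules in \cite{Seidel12} and of the straightening argument in \cite{Kim}.

\begin{lemma}\label{lem:lift}
Let $\cA$ be a smooth proper $\Z$-graded $A_\infty$-algebra. Let $P$ be a perfect $\cA_{\Z/2}$-module such that $\Ext^{\mathrm{odd}}(P,P)=0$ and $\Ext^{\mathrm{even}}(P,P)$ is a local ring. Then $P$ is the folding of a perfect $\cA$-module, which is unique up to even shifts.
\end{lemma}
\begin{proof}
We may assume that $\cA$ and $P$ are minimal, hence finite-dimensional. Let $T$ be the bar coalgebra of $\cA$ and let $D$ be its degree operator. This is a coderivation whose commutator with the bar differential is the bar differential. The module structure is a differential $\partial$ on the cofree comodule $P\otimes T$.

Put $D_0=\id\otimes D$. Then $[D_0,\partial]-\partial$ is a closed odd comodule endomorphism. By hypothesis it equals $[\partial,h]$ for an even comodule endomorphism $h$. Thus $D_1=D_0+h$ is a coderivation over $D$ satisfying
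\[
[D_1,\partial]=\partial .
\]
The operator $D_1$ preserves the finite-dimensional subspaces of bounded length, so $P\otimes T$ is the direct sum of its generalized eigenspaces. We call the eigenvalues \emph{weights}. The coaction preserves total weight, and $\partial$ has weight $1$.

Choose an even, weight-preserving projection $p$ of $P\otimes T$ onto the invariant subspace $P\otimes1$. The coaction followed by $p\otimes\id$ is a comodule automorphism of $P\otimes T$, and it carries the weight grading to the tensor product grading. After this change of coordinates, the operations of $P$ are homogeneous. The module now splits according to the class of weight minus parity in $\C/2\Z$. It is indecomposable, so only one class occurs. Subtracting a constant from all weights makes $P$ a $\Z$-graded module. It is finite-dimensional and $\cA$ is smooth, so it is perfect.

Given two lifts, write an isomorphism of their foldings and its inverse as finite sums $\sum f_k$ and $\sum g_l$ of homogeneous maps. By locality, some $g_lf_k$ is invertible. Since $P$ is indecomposable, $f_k$ is an isomorphism between even shifts of the lifts.
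\end{proof}

By an autoequivalence we always mean an isomorphism class of invertible bimodules.

\begin{corollary}\label{cor:aut}
For a projective K3 surface $Y$, folding induces an isomorphism
\[
\Aut D^b(Y)/[2]\cong\Aut D^b(Y)_{\Z/2}.
\]
\end{corollary}
\begin{proof}
The $\Ext$-algebra of an invertible bimodule over $\cA_{\Z/2}$ is the folding of $HH^*(Y)$, which is even and local. Apply Lemma \ref{lem:lift} over $\cA\otimes\cA^{op}$ to the bimodule and to its inverse. The tensor products of the two lifts fold to the diagonal, so they are even shifts of the diagonal. This proves surjectivity, and uniqueness of lifts gives injectivity.
\end{proof}

\subsection{$A_\infty$-structures on a trivial extension}

Let $\mathfrak A_3$ be the graded category with objects $1,2,3$, whose only non-identity morphisms are one-dimensional spaces $1\to2$ and $2\to3$ in degree $1$. Let $B$ be the algebra obtained from $\mathfrak A_3^{\otimes3}$ by shifting objects so that all morphisms have degree $0$. Its objects form the grid $I=\{1,2,3\}^3$. The space $B(a,b)$ is one-dimensional if $b-a\in\{0,1\}^3$, and zero otherwise. The algebra is generated by the edges of the grid, and both compositions around each unit square are nonzero. Define the trivial extension
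\[
A=B\oplus B^\vee[-2].
\]

By \cite[Theorem 1.2]{FU}, $B$ is the endomorphism algebra of a tilting object in the category of maximally graded matrix factorizations of $x_1^4+x_2^4+x_3^4$. The following is therefore the Fermat quartic case of \cite[Theorem 1.6 and Sections 3--4]{LU}.

\begin{thm}[Lekili--Ueda]\label{thm:LU}
For $u\in\C^2$ there is a minimal $A_\infty$-structure $\cA_u$ on $A$ with $\Perf\cA_u\simeq\Perf[S_u/G]$, where $S_u$ is the quartic \eqref{eqn:quartic}. This family identifies $\C^2$ with the fine moduli scheme of minimal $A_\infty$-structures on $A$ up to gauge equivalence. The origin is the formal structure, and the rescaling $\mu^d\mapsto t^{d-2}\mu^d$ acts by $(u_1,u_4)\mapsto(t^2u_1,t^8u_4)$.
\end{thm}

The weights are twice the exponents of $x_0$. Indeed, scaling $x_0$ acts with weight one on the holomorphic two-form, and hence on the summand $B^\vee[-2]$, which has degree two.

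Since $A$ is concentrated in even degrees, a minimal structure has $\mu^d=0$ for odd $d$, and $\mu^4$ is a Hochschild cocycle.

\begin{corollary}\label{cor:recognition}
Let $\cA$ be a non-formal minimal $A_\infty$-structure on $A$ for which $\mu^4$ is a Hochschild coboundary. Then $\Perf\cA\simeq D^b(Y)$.
\end{corollary}
\begin{proof}
After a gauge transformation, $\mu^3=\mu^4=0$. The rescaled family $\{t^{d-2}\mu^d\}$ is then formal over $\C[t]/(t^3)$. Its classifying map $t\mapsto(t^2u_1,t^8u_4)$ thus vanishes modulo $t^3$, so $u_1=0$. Non-formality gives $u_4\neq0$, so $S_u$ is equivariantly isomorphic to the Fermat quartic. The derived McKay correspondence \cite{KV} gives $\Perf[S_u/G]\simeq D^b(Y)$.
\end{proof}

\section{Autoequivalences of K3 surfaces}

In this section $Y$ can be any complex projective K3 surface. Let $\Aut^0D^b(Y)$ be the group of autoequivalences acting trivially on cohomology. It contains the shift $[2]$ and the square $T_E^2$ of every spherical twist. A \emph{root} is a vector of square $-2$ in $N(Y)$.

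We use the following results of Bayer--Bridgeland \cite[Theorem 1.4 and Section 6]{BB}; see also \cite{NVdB}. In Picard rank one, each root is, up to sign, the Mukai vector of a unique spherical vector bundle.

\begin{thm}[Bayer--Bridgeland]\label{thm:BB}
If $Y'$ has Picard rank one, then $\Aut^0D^b(Y')/[2]$ is freely generated by the $T_S^2$, where $S$ runs over the spherical vector bundles. Up to shift, every spherical object is the image of such a bundle under an element of $\Aut^0D^b(Y')$.
\end{thm}

We transfer this information to higher Picard rank by deforming Fourier--Mukai kernels, a method that goes back to \cite{HMS,LO}. Fix a primitive ample class $\ell$, and put $N_\ell=H^0(Y;\Z)\oplus\Z\ell\oplus H^4(Y;\Z)$. Let $F$ be the free group with one generator $t_\delta$ for each pair of roots $\pm\delta\in N_\ell$.

\begin{proposition}\label{prop:free}
There is a homomorphism $r:\Aut^0D^b(Y)/[2]\to F$ such that $r(T_E^2)$ is conjugate to $t_\delta$ whenever $E$ is spherical with Mukai vector $\delta\in N_\ell$.
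\end{proposition}
\begin{proof}
Let $\cY$ be the universal deformation of $(Y,\ell)$, a projective scheme over $R=\C[[s_1,\dots,s_{19}]]$. Its geometric generic fiber $Y'$ has Picard group $\Z\ell$. The field of definition of $Y'$ is abstractly isomorphic to $\C$, so Theorem \ref{thm:BB} identifies $\Aut^0D^b(Y')/[2]$ with $F$.

Let $\mathcal P$ be the kernel of $\Phi\in\Aut^0D^b(Y)$. We first extend $\mathcal P$ to $\cY\times_R\cY$. Write $\cY_n$ for the restriction of $\cY$ to $R_n=R/\mathfrak m^{n+1}$, and $\mathfrak M_n$ for the algebraic space of simple perfect complexes on $\cY_n/R_n$ without negative self-extensions \cite{Lieblich}. Since $\Phi$ is an equivalence, $y\mapsto\Phi(\cO_y)$ is an open embedding $Y\to\mathfrak M_0$.

These complexes have Mukai vector $(0,0,1)$, and so have trivial determinant. The trace identifies their obstruction space with $H^2(\cO_Y)$, and identifies their obstruction with that of the determinant \cite{HT}. Hence $\mathfrak M_n$ is smooth over $R_n$ along $Y$. Its open subspace supported on $Y$ is therefore a deformation $\cY_n^\sharp$ of $Y$.

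The complexes have Euler characteristic $1$. Trivializing the determinant of their cohomology thus gives compatible universal complexes $\mathcal P_n$ on $\cY_n^\sharp\times_{R_n}\cY_n$. We have $\mathcal P_0\cong\mathcal P$, because the pushforward of $\mathcal P$ to the first factor has vanishing first Chern class.

The class $ch_2$ of the system $(\mathcal P_n)$ is horizontal for the Gauss--Manin connection and lies in $F^2H^4_{dR}$. At the closed point it is the class of the diagonal. The two formal deformations $(\cY^\sharp_n)$ and $(\cY_n)$ consequently have the same periods, and the local Torelli theorem identifies them. By Grothendieck's existence theorem for perfect complexes \cite{Lieblich}, the $\mathcal P_n$ come from a perfect complex on $\cY\times_R\cY$.

This extension is unique up to isomorphism, since $\Ext^1(\mathcal P,\mathcal P)=HH^1(Y)=0$. Extension is therefore compatible with convolution, and it sends the diagonal to the diagonal. Restricting to $Y'$ gives a homomorphism $\Aut^0D^b(Y)\to\Aut D^b(Y')$ that preserves $[2]$. Its image acts trivially on cohomology, by smooth proper base change. This defines $r$.

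Finally, suppose that $E$ is spherical with Mukai vector in $N_\ell$. Its determinant extends to $\cY$, so $E$ extends too, and gives a spherical object $E'$ on $Y'$ with the same Mukai vector. The kernel of the relative twist extends the kernel of $T_E$. Hence $r(T_E^2)=T_{E'}^2$, which is conjugate to $t_\delta$ by Theorem \ref{thm:BB}.
\end{proof}

\section{Geometry}

We now construct the Lagrangian spheres and the relation among them. All smooth Gushel--Mukai fourfolds are deformation equivalent \cite{Debarre}, and hence symplectomorphic for their monotone forms. We are therefore free to choose a convenient one. We normalize $[\omega]=c_1(X)$. The manifold $X$ is simply connected with torsion-free cohomology, $H_2(X)\cong\Z$, and its minimal Chern number is $2$.

\subsection{Milnor fibers and their monodromy}

Give $x_1,\dots,x_5$ the weights $1,1,1,2,2$. Let $\cU$ be the space of polynomials of weighted degree $4$ whose top-degree part has an isolated critical point. Let $\cU^\circ\subset\cU$ be the subset of those with smooth zero set. Every $f\in\cU$ has $27$ critical points, counted with multiplicity. Put
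\[
\rho=\lVert x'\rVert^2+\lVert x'\rVert^4+|x_4|^2+|x_5|^2,\qquad x'=(x_1,x_2,x_3).
\]
This function is strictly plurisubharmonic. Rescaling by the weights shows that all large level sets of $\rho$ are transverse to $f^{-1}(0)$, uniformly for $f$ in a compact subset of $\cU$. For $f\in\cU^\circ$ and large $R$, the Stein domain
\[
M_f=f^{-1}(0)\cap\{\rho\leq R\}
\]
is thus a model for the Milnor fiber of $W$. It is homotopy equivalent to a wedge of $27$ four-spheres.

Lagrangian spheres can be \emph{transported} along any path of Stein domains. The completions are identified by Moser's argument \cite{CE}, and the Liouville flow brings a compact Lagrangian back into the domain. The result is well-defined up to Lagrangian isotopy.

By \cite[Theorem 1.1]{FU}, a Morsification of $W$ has a distinguished basis of vanishing cycles $\{V_a\}_{a\in I}$, ordered lexicographically, whose directed Fukaya category is $\mathfrak A_3^{\otimes3}$. We shift their gradings so that it becomes $B$. We keep the notation $V_a$ for their transports along a fixed path in $\cU^\circ$.

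\begin{lemma}\label{lem:orbit}
The transport of $V_a$ around any loop in $\cU^\circ$ is Lagrangian isotopic to the image of some $V_b$ under a word in the Dehn twists $\tau_{V_c}^{\pm1}$.
\end{lemma}
\begin{proof}
We may base the loop at the Morsification $f$. The transported sphere is the vanishing cycle of a path $(g_s)_{s\in[0,1]}$ in $\cU$, consisting of the loop and a distinguished path in the line $\{f-c\mid c\in\C\}$. The polynomials with fewer than $27$ distinct critical values form a proper complex subvariety of $\cU$. After a small perturbation of the loop, the path avoids them.

Choose an isotopy $\chi_s$ of $\C$, with $\chi_0=\id$, that carries the critical values of $f$ to those of $g_s$. Put $c(s)=\chi_s^{-1}(0)$. Then
\[
s\mapsto g_{\lambda s}-\chi_{\lambda s}(c(s)),\qquad \lambda\in[0,1],
\]
is a homotopy of vanishing paths starting at $f$. It joins $g_s$ to the path $f-c(s)$. The latter is homotopic to a loop of regular values of $f$ followed by a distinguished path. The Picard--Lefschetz theorem \cite[Section 16]{SeidelBook} finishes the proof.
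\end{proof}

We will use one particular loop. Define
\begin{equation}\label{eqn:f-beta}
f_\beta=W+(1+\beta x_1)^4 .
\end{equation}
If $\beta^4\neq-1$, then $x_1^4+(1+\beta x_1)^4$ has four simple roots, so $f_\beta\in\cU^\circ$. Fix a loop $\gamma$ in $\C\setminus\{\beta^4=-1\}$, based at $0$, along which $1+\beta^4$ winds once around the origin.

\begin{lemma}\label{lem:monodromy}
The monodromy of the family $M_{f_\beta}$ along $\gamma$ acts nontrivially on $H_4(M_{f_0})$.
\end{lemma}
\begin{proof}
Write $M=M_{f_0}$, and let $\sigma$ be its automorphism $x_1\mapsto ix_1$. Scaling the lower-order terms to zero identifies the family of boundaries with the family of links of
\[
(1+\beta^4)x_1^4+x_2^4+x_3^4+x_4^2+x_5^2 .
\]
The monodromy on $H_4(\partial M)$ is therefore $\sigma^{\pm1}$. The same holds on the image of $H_4(\partial M)$ in $H_4(M)$, which is the radical of the intersection form.

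By Pham's description \cite[Section 9]{Milnor}, $H_4(M;\C)$ is a sum of lines indexed by $(k_1,k_2,k_3)\in\{1,2,3\}^3$. On such a line $\sigma$ acts by $i^{k_1}$, and the Milnor monodromy acts by $i^{k_1+k_2+k_3}$. The radical is the fixed space of the Milnor monodromy, so it has dimension $6$. Since $i^{k_1}\neq1$, the map $\sigma$ acts nontrivially on it.
\end{proof}

\subsection{A loop of Milnor fibers in a Gushel--Mukai fourfold}

Represent points of $\Gr(2,5)$ as row spaces of matrices $(P\mid Q\mid c)$, where $P,Q$ are $2\times2$ blocks and $c$ is a column. Write $P^\sharp$ for the adjugate of $P$. A basis of Pl\"ucker coordinates is given by $p_0=\det P$, $p_2=\det Q$, the entries of $P^\sharp c$ and $Q^\sharp c$, and the four functions defined by
\[
P^\sharp Q=\begin{pmatrix}p_1+n_0&n_1\\ n_2&p_1-n_0\end{pmatrix}.
\]
Up to sign, $2n_0$ is the sum of the minors on the columns $(1,4)$ and $(2,3)$. This is a skew form of rank $4$, so the hyperplane section $Z=\{n_0=0\}$ is a smooth fivefold. Its smooth quadric sections are Gushel--Mukai fourfolds.

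For $t>0$, define the quadrics
\begin{equation}\label{eqn:quadric}
w=\det(P^\sharp c,Q^\sharp c),\qquad q_t=p_0^2+p_2^2-t^{-2}(n_1^2+n_2^2)-2t^{-1}w .
\end{equation}
The automorphism $g_\beta:(P\mid Q\mid c)\mapsto(P+\beta Q\mid Q\mid c)$ adds a scalar matrix to $P^\sharp Q$, and adds $\beta Q^\sharp c$ to $P^\sharp c$. It therefore fixes $n_0,n_1,n_2,p_2$ and $w$. In particular, it preserves $Z$.

Define an isomorphism $\varphi_t:\C^5\to Z\cap\{p_0\neq0\}$ by
\[
P=\id,\quad Q=\begin{pmatrix}x_1&ty\\ tz&x_1\end{pmatrix},\quad c=\begin{pmatrix}x_2\\x_3\end{pmatrix},
\qquad\text{where}\quad y=ix_4-x_3^2,\quad z=ix_5+x_2^2 .
\]
In this chart $n_1=ty$, $n_2=tz$ and $w=t(yx_3^2-zx_2^2)$. Moreover,
\[
-y^2-2yx_3^2=x_3^4+x_4^2,\qquad -z^2+2zx_2^2=x_2^4+x_5^2 .
\]
Setting $\psi_\beta=g_\beta\circ\varphi_t$, we obtain
\begin{equation}\label{eqn:chart}
q_t\circ\psi_\beta=\bigl((1+\beta x_1)^2-\beta^2t^2yz\bigr)^2+(x_1^2-t^2yz)^2+x_2^4+x_3^4+x_4^2+x_5^2 .
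\end{equation}
As $t\to0$, this converges to $f_\beta$. Thus the whole family \eqref{eqn:f-beta} is approximated by a single quadric section of $Z$, viewed in varying charts.

We also record for later use that
\begin{equation}\label{eqn:singular}
(q_1-p_0^2)\circ\varphi_1=W-2x_1^2yz+y^2z^2 .
\end{equation}
The last two terms have weighted degree greater than $4$. Hence a quadric section of $Z$ has a semi-quasihomogeneous singularity with principal part $W$.

\begin{proposition}\label{prop:relation}
There is a symplectic embedding into $X$ of a Liouville domain $M$ deformation equivalent to the Milnor fiber of $W$, with the following property. There are $a,b\in I$ and a word $\phi$ in the Dehn twists $\tau_{V_c}^{\pm1}$ such that $\phi(V_b)$ is Hamiltonian isotopic to $V_a$ in $X$, but
\[
[\phi(V_b)]\neq\pm[V_a]\quad\text{in }H_4(M).
\]
\end{proposition}
\begin{proof}
Fix $R$ large enough for the loop $\gamma$. Choose $t$ small, and then a small generic quadric $q'$. By Bertini's theorem, $X=Z\cap\{q_t+q'=0\}$ is smooth. By \eqref{eqn:chart}, the functions $F_\beta=(q_t+q')\circ\psi_\beta$, for $\beta\in\gamma$, are as $C^1$-close to $f_\beta$ on $\{\rho\leq R\}$ as we wish. Hence
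\[
M_\beta=F_\beta^{-1}(0)\cap\{\rho\leq R\}
\]
is a loop of Stein domains, and linear interpolation gives a homotopy to the loop $M_{f_\beta}$. Each $M_\beta$ is embedded holomorphically in $X$ by $\psi_\beta$.

We next make these embeddings symplectic. Take $\omega$ to be a multiple of the Fubini--Study form. Then $\psi_\beta^*\omega=dd^c\phi_\beta$, where $\phi_\beta$ is a positive multiple of the logarithm of the norm of the Pl\"ucker vector. The function $\phi_\beta$ is proper and bounded below. Uniformly for $\beta\in\gamma$, choose in turn constants $C$, $R'>R$ and $\epsilon>0$ with
\[
\phi_\beta<C-1\ \text{ on }\{\rho\leq R\},\qquad \phi_\beta>C+2\ \text{ on }\{\rho\geq R'\},\qquad \epsilon R'<1 .
\]
On $\{\rho\leq R'\}$, replace $\phi_\beta$ by the regularized maximum of $\phi_\beta$ and $C+\epsilon\rho$. This defines a K\"ahler form $\omega_\beta$ on $Z$, cohomologous to $\omega$, whose pullback to $\{\rho\leq R\}$ is $\epsilon\,dd^c\rho$. Apply Moser's argument on $X$ to the linear path from $\omega_\beta$ to $\omega$. We obtain symplectic embeddings
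\[
j_\beta:(M_\beta,\epsilon\,dd^c\rho)\to(X,\omega),
\]
depending smoothly on $\beta\in\gamma$. Put $M=M_0$, embedded by $j_0$.

The $V_a$ form a basis of $H_4(M)$. By Lemma \ref{lem:monodromy}, some $V_a$ is transported around $\gamma$ to a sphere $V'$ with $[V']\neq[V_a]$. Applying $j_\beta$ to the transported spheres gives a Lagrangian isotopy in $X$ from $V_a$ to $V'$. It is Hamiltonian because $H^1(S^4)=0$. We cannot have $[V']=-[V_a]$ either, since the two spheres have the same class in $H_4(X)$, and that class has square $2$. By Lemma \ref{lem:orbit}, $V'$ is isotopic in $M$ to some $\phi(V_b)$.
\end{proof}

\subsection{Floer cohomology}

We use the monotone Fukaya category of \cite{Sheridan}. Since $c_1(X)$ is divisible by $2$, the spheres $V_a\subset X$ carry $\Z/4$-gradings, obtained by reducing their $\Z$-gradings in $M$. Let $\cV$ be the full subcategory with these objects, and let
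\[
H=\bigoplus_{a,b\in I}HF^*(V_a,V_b)
\]
be its cohomology algebra, computed in $X$. The weak proper Calabi--Yau structure gives a trace $\tr:H\to\C$ for which the pairing $\tr(xy)$ is graded symmetric and nondegenerate.

\begin{lemma}\label{lem:floer}
The algebra $H$ is concentrated in degree $0$ modulo $4$. The units and the spaces $HF^*(V_a,V_b)$ with $a<b$ span a subalgebra isomorphic to $B$.
\end{lemma}
\begin{proof}
Put the spheres in general position, and consider the holomorphic strips and triangles that define $\mu^1$ and $\mu^2$ for distinct spheres. Each has a class in $H_2(X,M)\cong H_2(X)$. Write its Chern number as $2k$. With respect to the $\Z$-grading in $M$, the curve contributes a term of degree $2-d-4k$ to $\mu^d$. Its area is $2k$ plus a sum of differences of primitives of the Liouville form at the corners.

Flowing the spheres backwards along the Liouville field makes these differences as small as we like. Positivity of area then forces $k\geq0$. A curve with $k=0$ has too little area to cross a fixed collar of $\partial M$, by the monotonicity lemma, so it lies in $M$.

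Weight each curve by $q^k$, where $q$ has degree $4$. The Floer complexes become $\Z$-graded complexes of finite free $\C[q]$-modules, which reduce modulo $q$ to the Floer complexes in $M$. For $a<b$, the cohomology of this reduction is $B(a,b)$, in degree $0$. The cohomology over $\C[q]$ is therefore $B(a,b)\otimes\C[q]$. A product of degree $0$ classes has degree $0$, so it has no terms involving $q$. Setting $q=1$ proves the second assertion.

For the first, the spaces with $a>b$ are dual to those with $a<b$ under a pairing of degree $4$. Finally, $CF^*(V_a,V_a)$ has a Morse model with two generators, of degrees $0$ and $4$.
\end{proof}

\section{Mirror symmetry and applications}

We first identify $\cV$ using the integer grading from \cite{Kim} and the relation from Proposition \ref{prop:relation}. We then prove split-generation and turn to symplectic mapping classes.

\subsection{The integer grading}

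Part (1) of the following theorem is contained in \cite[Section 5.2]{Kim}, which builds on \cite{BMP}. Part (2) combines the computation of infinitesimal dimensions \cite[Theorem 1.11]{Kim} with the straightening theorem \cite[Theorem 1.4]{Kim}.

\begin{thm}[Kim]\label{thm:Kim}
Let $X$ be a smooth Gushel--Mukai fourfold.
\begin{enumerate}
\item We have $QH^*(X)_0=\C\pi_0\oplus\Lambda_\C\oplus\C\nu$, where $\pi_0$ and $\nu$ come from $\Gr(2,5)$. Every Lagrangian sphere in $X$ is an object of $\cF(X)_0$, and its class lies in $\Lambda$.
\item The full subcategory on finitely many Lagrangian spheres has a minimal model with an additional $\C$-valued weight grading, for which $\mu^d$ has weight $2-d$. Each $HF^*(L,L)$ is spanned by the unit, of weight $0$, and a class of weight $2$.
\end{enumerate}
\end{thm}

\begin{proposition}\label{prop:graded}
The category $\cV$ is quasi-isomorphic to the folding of a minimal $A_\infty$-structure $\cA$ on $A$, for which $\mu^4$ is a Hochschild coboundary.
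\end{proposition}
\begin{proof}
Take the weight-graded model from Theorem \ref{thm:Kim}. For any constants $c_a\in\C$, we may add $c_b-c_a$ to the weights on $HF^*(V_a,V_b)$ without affecting homogeneity.

The edges of the grid $I$ correspond to one-dimensional morphism spaces, so each has a weight. The two compositions around a unit square are nonzero elements of the same one-dimensional space. Hence the edge weights form a $1$-cocycle on the square complex of the grid. This complex is simply connected, so we can choose the $c_a$ to make every edge weight zero. Then all of $B\subset H$ has weight $0$.

Suppose that $a<b$ and $B(a,b)\neq0$. Let $x$ and $x^*$ generate $HF^*(V_a,V_b)$ and $HF^*(V_b,V_a)$. The product $x^*x\in HF^*(V_a,V_a)$ is homogeneous and has nonzero trace, so its weight is $0$ or $2$. If the weight were $0$, then $x^*x$ would be invertible. Multiplication by $x$ would then embed the two-dimensional space $HF^*(V_a,V_a)$ in the line $HF^*(V_a,V_b)$, which is impossible. Thus $x^*$ has weight $2$.

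We conclude that $H=B\oplus H_2$, where $H_2$ has weight $2$ and $\dim H_2=\dim B$. In particular $H_2\cdot H_2=0$. The trace therefore pairs $H_2$ perfectly with $B$, and its symmetry makes $H_2\to B^\vee$ an isomorphism of bimodules. Hence $H\cong A$ as a weight-graded algebra. The weights are even integers, so they lift the $\Z/2$-grading. This defines $\cA$.

By Lemma \ref{lem:floer}, a $\Z/4$-graded minimal model of $\cV$ has $\mu^d=0$ unless $d\equiv2\pmod4$. In particular it has $\mu^4=0$. A $\Z/2$-graded gauge transformation from this model to $\cA_{\Z/2}$ has no quadratic term, since $H$ is even. It therefore changes $\mu^4$ by the Hochschild coboundary of its cubic term. Taking the homogeneous component of this primitive proves the last assertion.
\end{proof}

\subsection{Non-formality}

We use Seidel's exact triangle \cite{SeidelBook} in its monotone version \cite{WW,MW}, and only at the level of objects. For Lagrangian spheres $L,K\subset X$, it gives a quasi-isomorphism
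\begin{equation}\label{eqn:triangle}
\tau_L(K)\simeq T_L(K)=\mathrm{Cone}\bigl(HF^*(L,K)\otimes L\to K\bigr).
\end{equation}
It follows that $\tau_L^{-1}(K)\simeq T_L^{-1}(K)$ as well. In complex dimension four, the Euler characteristic of $HF^*(L,K)$ is the intersection number $[L]\cdot[K]$.

\begin{proposition}\label{prop:nonformal}
The $A_\infty$-algebra $\cA$ is not formal.
\end{proposition}
\begin{proof}
Suppose that it is formal. The quotient of $A$ by its radical then defines an $A_\infty$-functor from $\cV$ to the semisimple category $\C^I$. Extend this functor to twisted complexes and take Euler characteristics. We obtain a function
\[
m:\operatorname{Ob}\Tw\cV\to\Z^I=H_4(M)
\]
which is invariant under quasi-isomorphism, is additive in exact triangles, and satisfies $m(V_a)=[V_a]$.

Let $K\subset M$ be an oriented Lagrangian sphere which is quasi-isomorphic in $\cF(X)_0$ to an object of $\Tw\cV$, and suppose that $m(K)=[K]$. By \eqref{eqn:triangle}, the spheres $\tau_{V_c}^{\pm1}(K)$ also lie in $\Tw\cV$, and
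\[
m\bigl(\tau_{V_c}^{\pm1}(K)\bigr)=[K]-([V_c]\cdot[K])\,[V_c].
\]
By the Picard--Lefschetz formula, the right-hand side is the class of $\tau_{V_c}^{\pm1}(K)$ in $H_4(M)$. By induction, the sphere $\phi(V_b)$ of Proposition \ref{prop:relation} satisfies $m(\phi(V_b))=[\phi(V_b)]$.

On the other hand, $\phi(V_b)$ is Hamiltonian isotopic to $V_a$ in $X$. It is thus quasi-isomorphic to $V_a$ or to its shift, so $[\phi(V_b)]=\pm[V_a]$. This contradicts Proposition \ref{prop:relation}.
\end{proof}

\subsection{The mirror theorem}

Ganatra's automatic generation theorem \cite[Theorem 3 and Corollary 9]{Ganatra} applies to a homologically smooth full subcategory of a monotone Fukaya summand. It states that if the even Hochschild cohomology of the subcategory has dimension at least that of the corresponding even quantum cohomology, then the subcategory split-generates, and the open--closed and closed--open maps are isomorphisms.

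\begin{thm}\label{thm:mirror}
The spheres $V_a$ split-generate $\cF(X)_0$, the open--closed and closed--open maps of this summand are isomorphisms, and $D^\pi\cF(X)_0\simeq D^b(Y)_{\Z/2}$.
\end{thm}
\begin{proof}
Propositions \ref{prop:graded} and \ref{prop:nonformal} verify the hypotheses of Corollary \ref{cor:recognition}. Hence $\Perf\cA\simeq D^b(Y)$, and folding gives $\Perf\cV\simeq D^b(Y)_{\Z/2}$. In particular $\cV$ is homologically smooth, and
\[
\dim HH^{\mathrm{even}}(\cV)=\dim HH^*(Y)=24=\dim QH^*(X)_0 .
\]
Ganatra's theorem now applies.
\end{proof}

\begin{thm}\label{thm:lattice}
Every oriented Lagrangian sphere $L\subset X$ corresponds to the folding of a spherical object $E_L\in D^b(Y)$, unique up to even shifts. There is an isometry $\Lambda(-1)\cong N(Y)$ sending $[L]$ to the Mukai vector $v(E_L)$ for every $L$. The transcendental lattice of $Y$ is $\diag(2,2)$.
\end{thm}
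\begin{proof}
By Theorem \ref{thm:Kim}, $HF^*(L,L)\cong\C[x]/(x^2)$ is even and local. Lemma \ref{lem:lift} provides $E_L$. Its $\Ext$-algebra is two-dimensional, so it is spherical by Serre duality. For any two spheres,
\[
\langle v(E_L),v(E_K)\rangle=-\chi(E_L,E_K)=-[L]\cdot[K].
\]
The vanishing cycles of a Lefschetz pencil of quadric sections of $Z$ are Lagrangian spheres whose classes generate $\Lambda$. This lattice is nondegenerate of rank $22$, while $N(Y)$ has rank at most $22$. Hence $[L]\mapsto v(E_L)$ extends to an isometric embedding $\Lambda(-1)\to N(Y)$ of finite index.

By \eqref{eqn:lattice}, the discriminant form of $\Lambda$ takes the values $\frac12,\frac12,1$ modulo $2$ on its nonzero elements. So $\Lambda$ has no proper even overlattice, and the embedding is onto. The transcendental lattice of $Y$ is then even and positive definite, of rank $2$ and determinant $4$. The only such lattice is $\diag(2,2)$.
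\end{proof}

\subsection{Symplectic mapping classes}

Symplectomorphisms act on $\cF(X)_0$, compatibly with the open--closed map, and Hamiltonian ones act trivially. Since $X$ is simply connected, Theorem \ref{thm:mirror} and Corollary \ref{cor:aut} give a homomorphism
\[
\Theta:\pi_0\Symp(X,\omega)\to\Aut D^b(Y)/[2].
\]
It satisfies $\Theta(\phi)(E_L)\cong E_{\phi(L)}$ up to even shifts.

We also need Ebeling's theorem on complete vanishing lattices \cite[Chapter 5]{Ebeling}, in the form used by Beauville \cite{Beauville}. Consider the even-dimensional members of a very ample linear system. Suppose that some member has an isolated singularity which is not simple, parabolic or hyperbolic. Then the vanishing lattice is complete. This has two consequences: the reflections in vanishing cycles generate $O^\#$, and every root of divisibility one is the class of a vanishing cycle.

By \eqref{eqn:singular}, the theorem applies to the quadric sections of $Z$. Thus Dehn twists realize all of $O^\#(\Lambda)$, and
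\begin{equation}\label{eqn:roots}
\text{every }\delta\in\Lambda\text{ with }\delta^2=2\text{ and }\delta\cdot\Lambda=\Z\text{ is the class of a Lagrangian sphere.}
\end{equation}

\begin{thm}\label{thm:image}
The image of $\Symp(X,\omega)$ in $\Aut H^*(X;\Z)$ maps isomorphically onto $O^\#(\Lambda)$ by restriction. Moreover, $\Theta(\mathcal I(X))\subset\Aut^0D^b(Y)/[2]$.
\end{thm}
\begin{proof}
Let $\phi$ be a symplectomorphism. In terms of Schubert classes, $c_1(X)=2\sigma_1$ and $c_2(X)=3\sigma_2+4\sigma_{11}$. These classes generate the image of $H^*(\Gr(2,5);\mathbb Q)$. Hence $\phi$ fixes that image, preserves $\Lambda$, and acts on $H^*(X;\Z)$ in a way determined by its action on $\Lambda$.

The open--closed map is an equivariant isomorphism
\[
HH_{-2}(Y)\oplus HH_0(Y)\oplus HH_2(Y)\cong\C\pi_0\oplus\Lambda_\C\oplus\C\nu .
\]
It sends the class of the identity of $E_L$, which lies in $HH_0(Y)$, to the Poincar\'e dual of $[L]$. By dimension, it identifies $HH_0(Y)$ with $\Lambda_\C$. Since $\phi$ fixes $\pi_0$ and $\nu$, the autoequivalence $\Theta(\phi)$ acts trivially on $HH_*(Y)/HH_0(Y)$. It preserves degrees, so it acts trivially on $HH_2(Y)$.

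The action on $HH_2(Y)\cong H^{2,0}(Y)$ agrees with that of the cohomological Fourier--Mukai transform \cite{MS}. Therefore $\Theta(\phi)$ acts trivially on the transcendental lattice. On $N(Y)\cong\Lambda(-1)$ it acts by $\phi_*$, by Theorem \ref{thm:lattice}. This proves the second assertion.

The full Mukai lattice is unimodular, so $\phi_*$ acts trivially on the discriminant group of $\Lambda$. By \cite{HMS}, every autoequivalence of $Y$ preserves the orientation of positive definite four-planes in the Mukai lattice. As the transcendental plane is fixed, $\phi_*$ preserves the orientation of negative definite planes in $\Lambda_{\mathbb R}$. Thus $\phi_*\in O^\#(\Lambda)$. Surjectivity follows from Ebeling's theorem.
\end{proof}

\begin{thm}\label{thm:torelli}
Both $\mathcal I(X)$ and the kernel of $\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)$ surject onto free groups of infinite rank.
\end{thm}
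\begin{proof}
Choose a primitive ample class $\ell$ on $Y$. Proposition \ref{prop:free} and Theorem \ref{thm:image} give a homomorphism
\[
r\circ\Theta:\mathcal I(X)\to F .
\]
For $k\in\Z$, let $\delta_k\in N_\ell$ be the Mukai vector of the line bundle with first Chern class $k\ell$. These roots are pairwise distinct up to sign, and each pairs to $-1$ with the class of a point. By \eqref{eqn:roots} and Theorem \ref{thm:lattice}, there are Lagrangian spheres $L_k$ whose mirror objects $E_k$ have Mukai vectors $\delta_k$. The squared Dehn twists $\tau_{L_k}^2$ lie in $\mathcal I(X)$.

Consider
\[
\Psi_k=\Theta(\tau_{L_k}^2)^{-1}\,T_{E_k}^2\in\Aut^0D^b(Y)/[2].
\]
By \eqref{eqn:triangle} and the uniqueness in Lemma \ref{lem:lift}, $\Psi_k$ fixes $E_0$ and $E_1$ up to even shifts. It therefore commutes with $T_{E_0}^2$ and $T_{E_1}^2$. The images of these two elements in $F$ are conjugate to distinct free generators, so they do not lie in a common cyclic subgroup. The centralizer of a nontrivial element of a free group is cyclic, so $r(\Psi_k)=1$.

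It follows that $r\Theta(\tau_{L_k}^2)$ is conjugate to $t_{\delta_k}$ for every $k$. The subgroup $r\Theta(\mathcal I(X))\subset F$ is free, and its image in the abelianization of $F$ has infinite rank. So it is a free group of infinite rank.

Finally, a Dehn twist along a four-sphere has finite order in the smooth mapping class group \cite{KRW}. The kernel of $\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)$ is thus a subgroup of $\mathcal I(X)$ containing a nonzero power of each $\tau_{L_k}^2$. The same argument applies to its image in $F$.
\end{proof}

\begin{thebibliography}{NVdB24}

\bibitem[BB17]{BB}
A.~Bayer, \& T.~Bridgeland.
\newblock Derived automorphism groups of K3 surfaces of Picard rank 1.
\newblock {\em Duke Math. J.}, 166(1):75--124, 2017.

\bibitem[Bea86]{Beauville}
A.~Beauville.
\newblock Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes.
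\newblock In {\em Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BMP26]{BMP}
V.~Benedetti, L.~Manivel, \& N.~Perrin.
\newblock Quantum cohomology and irrationality of Gushel--Mukai fourfolds.
\newblock Preprint arXiv:2603.17487.

\bibitem[CE12]{CE}
K.~Cieliebak, \& Y.~Eliashberg.
\newblock {\em From Stein to Weinstein and back}.
\newblock Amer. Math. Soc., 2012.

\bibitem[Deb20]{Debarre}
O.~Debarre.
\newblock Gushel--Mukai varieties.
\newblock Preprint arXiv:2001.03485.

\bibitem[DIM15]{DIM}
O.~Debarre, A.~Iliev, \& L.~Manivel.
\newblock Special prime Fano fourfolds of degree 10 and index 2.
\newblock In {\em Recent advances in algebraic geometry}, Cambridge University Press, 2015.

\bibitem[Ebe87]{Ebeling}
W.~Ebeling.
\newblock {\em The monodromy groups of isolated singularities of complete intersections}.
\newblock Lecture Notes in Math. 1293, Springer, 1987.

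\bibitem[FU11]{FU}
M.~Futaki, \& K.~Ueda.
\newblock Homological mirror symmetry for Brieskorn--Pham singularities.
\newblock {\em Selecta Math. (N.S.)}, 17(2):435--452, 2011.

\bibitem[Gan16]{Ganatra}
S.~Ganatra.
\newblock Automatically generating Fukaya categories and computing quantum cohomology.
\newblock Preprint arXiv:1605.07702.

\bibitem[HMS09]{HMS}
D.~Huybrechts, E.~Macr\`i, \& P.~Stellari.
\newblock Derived equivalences of K3 surfaces and orientation.
\newblock {\em Duke Math. J.}, 149(3):461--507, 2009.

\bibitem[HT10]{HT}
D.~Huybrechts, \& R.~Thomas.
\newblock Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes.
\newblock {\em Math. Ann.}, 346(3):545--569, 2010.

\bibitem[KV00]{KV}
M.~Kapranov, \& E.~Vasserot.
\newblock Kleinian singularities, derived categories and Hall algebras.
\newblock {\em Math. Ann.}, 316(3):565--576, 2000.

\bibitem[KRW23]{KRW}
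A.~Keating, \& O.~Randal-Williams.
\newblock On the order of Dehn twists.
\newblock {\em New York J. Math.}, 29:203--212, 2023.

\bibitem[Kim26]{Kim}
Y.~Kim.
\newblock Calabi--Yau dimensions of monotone Fukaya summands from infinitesimal gradings.
\newblock Preprint arXiv:2611.23163.

\bibitem[LU22]{LU}
Y.~Lekili, \& K.~Ueda.
\newblock Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures.
\newblock {\em J. Topol.}, 15(3):1058--1106, 2022.

\bibitem[Lie06]{Lieblich}
M.~Lieblich.
\newblock Moduli of complexes on a proper morphism.
\newblock {\em J. Algebraic Geom.}, 15(1):175--206, 2006.

\bibitem[LO15]{LO}
M.~Lieblich, \& M.~Olsson.
\newblock Fourier--Mukai partners of K3 surfaces in positive characteristic.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 48(5):1001--1033, 2015.

\bibitem[MS09]{MS}
E.~Macr\`i, \& P.~Stellari.
\newblock Infinitesimal derived Torelli theorem for K3 surfaces.
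\newblock {\em Int. Math. Res. Not.}, (17):3190--3220, 2009.

\bibitem[MW18]{MW}
C.~Y.~Mak, \& W.~Wu.
\newblock Dehn twist exact sequences through Lagrangian cobordism.
\newblock {\em Compos. Math.}, 154(12):2485--2533, 2018.

\bibitem[Mil68]{Milnor}
J.~Milnor.
\newblock {\em Singular points of complex hypersurfaces}.
\newblock Princeton University Press, 1968.

\bibitem[NVdB24]{NVdB}
A.~Nordskova, \& M.~Van den Bergh.
\newblock Groups generated by spherical twists on K3 surfaces and full exceptional collections on Fano threefolds.
\newblock Preprint arXiv:2412.06023.

\bibitem[Sei08]{SeidelBook}
P.~Seidel.
\newblock {\em Fukaya categories and Picard--Lefschetz theory}.
\newblock European Math. Soc., 2008.

\bibitem[Sei12]{Seidel12}
P.~Seidel.
\newblock Lagrangian homology spheres in $A_m$ Milnor fibres via $\C^*$-equivariant $A_\infty$-modules.
\newblock {\em Geom. Topol.}, 16(4):2343--2389, 2012.

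\bibitem[Sei15]{SeidelQuartic}
P.~Seidel.
\newblock Homological mirror symmetry for the quartic surface.
\newblock {\em Mem. Amer. Math. Soc.}, 236(1116), 2015.

\bibitem[She16]{Sheridan}
N.~Sheridan.
\newblock On the Fukaya category of a Fano hypersurface in projective space.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 124:165--317, 2016.

\bibitem[SS20]{SheridanSmith}
N.~Sheridan, \& I.~Smith.
\newblock Symplectic topology of K3 surfaces via mirror symmetry.
\newblock {\em J. Amer. Math. Soc.}, 33(3):875--915, 2020.

\bibitem[Smir22]{Smirnov}
G.~Smirnov.
\newblock Symplectic mapping class groups of K3 surfaces and Seiberg--Witten invariants.
\newblock {\em Geom. Funct. Anal.}, 32(2):280--301, 2022.

\bibitem[Smi12]{Smith}
I.~Smith.
\newblock Floer cohomology and pencils of quadrics.
\newblock {\em Invent. Math.}, 189(1):149--250, 2012.

\bibitem[Vin83]{Vinberg}
\`E.~B.~Vinberg.
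\newblock The two most algebraic K3 surfaces.
\newblock {\em Math. Ann.}, 265(1):1--21, 1983.

\bibitem[WW16]{WW}
K.~Wehrheim, \& C.~Woodward.
\newblock Exact triangle for fibered Dehn twists.
\newblock {\em Res. Math. Sci.}, 3, Paper No. 17, 2016.

\end{thebibliography}
\end{document}
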